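# Strong Negative Type in Almost Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Real hyperbolic spaces have strong negative type. We ask whether this persists when the curvature is only uniformly close to $-1$, together with finitely many derivatives. We show that it persists exactly in dimensions at most four. From dimension six on there is rigidity: the universal cover of a closed almost hyperbolic manifold has negative type only if its curvature is constant. The positive result implies that fundamental groups of sufficiently pinched negatively curved 4-manifolds have the Haagerup property, so none that is infinite has Kazhdan's property (T). We also answer a question of Lyons by showing that complex hyperbolic spaces have strong negative type.

## 1. Introduction

For a separable metric space $(X,d)$, let $P_1(X)$ be the set of Borel probability measures with finite first moment, and put
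$$Q(\theta):=-\iint d(x,y)\,d\theta(x)\,d\theta(y).$$
The space has *negative type* if $Q(\mu-\nu)\ge0$ for all $\mu,\nu\in P_1(X)$. It has *strong negative type*, a notion due to Zinger, Kakosyan and Klebanov (1992), if in addition equality forces $\mu=\nu$.

These conditions matter in three subjects. Negative type is equivalent to the existence of Lévy's Brownian motion indexed by $X$; see Gangolli (1967). Strong negative type is what makes the distance covariance test of Székely, Rizzo and Bakirov (2007) consistent against every alternative; see Lyons (2013). Finally, a group with a metrically proper isometric action on a space of negative type has the Haagerup property; see Cherix et al. (2001).

Few Riemannian manifolds are known to have negative type; Venet (2016) reviews the problem. Cartan–Hadamard surfaces do (Morozova and Chentsov, 1968; Chalopin, Chepoi and Naves, 2015). So do real and complex hyperbolic spaces, but not quaternionic ones (Faraut and Harzallah, 1974). Lyons (2014, 2020) proved strong negative type for real hyperbolic spaces and for subsets of spheres with at most one antipodal pair. In the first of these papers he raised the question for Cartan–Hadamard manifolds in general. The known proofs use harmonic analysis or a Crofton formula, and a typical metric in dimension three or more offers neither.

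We study the manifolds nearest to hyperbolic space. Call a complete Riemannian manifold *$\delta$-almost hyperbolic* if
$$|\nabla^j(\mathrm{Rm}-\mathrm{Rm}_{-1})|\le\delta\qquad(0\le j\le 1/\delta).$$
Here $\mathrm{Rm}_{-1}$ is the algebraic curvature tensor of constant curvature $-1$, and the norm is chosen so that sectional curvatures lie in $[-1-\delta,-1+\delta]$. No decay at infinity is assumed, and the metric need not be globally close to a hyperbolic one.

**Theorem 1.1.** *There is $\delta>0$ such that every simply connected $\delta$-almost hyperbolic manifold of dimension $n\le4$ has strong negative type.*

The following consequence needs no assumption on derivatives of curvature.

**Corollary 1.2.** *There is $\delta>0$ such that the fundamental group of every complete Riemannian 4-manifold with sectional curvatures in $[-1-\delta,-1]$ has the Haagerup property. In particular, if this group is infinite, then it does not have property (T).*

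For every $\delta$, Gromov and Thurston (1987) constructed such closed 4-manifolds with no hyperbolic metric. Their examples were cubulated by Giralt (2017), using the way they are built. For general hyperbolic groups, Bourdon (2016) obtained proper affine actions on $\ell^p$ for $p$ greater than the conformal dimension of the boundary. That dimension is at least 3 for a closed 4-manifold, so this does not reach Hilbert space. We know of no earlier result that derives the Haagerup property from pinching in dimension four.

In higher dimensions the behavior is the opposite.

**Theorem 1.3.** *For each $n\ge6$ there is $\delta>0$ with the following property. The universal cover of a closed $\delta$-almost hyperbolic $n$-manifold has negative type if and only if its curvature is constant.*

Thus Theorem 1.1 fails for every $n\ge6$. It also fails for $n=5$.

**Proposition 1.4.** *For every $\delta>0$, some simply connected, homogeneous, $\delta$-almost hyperbolic 5-manifold does not have negative type.*

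We do not know whether Theorem 1.3 holds for $n=5$, nor whether Corollary 1.2 holds in higher dimensions.

The threshold has a simple source. Let $V$ be the gradient of a Busemann function. Negative type amounts to positivity of the kernel $-V_xV_y\,d(x,y)$, which decays roughly like $e^{-2d}$. Such decay gives a bounded operator on $L^2$ when $2>(n-1)/2$, and positivity can then be checked locally. When $2<(n-1)/2$, distant pairs of points dominate. They produce a quadratic form on symmetric tensor fields at infinity. Constant curvature involves only multiples of the identity, where this form is positive. Variable curvature also involves traceless tensors, where it can be negative.

The localization we use is the IMS method (Cycon et al., 1987), with a partition of unity obtained by averaging along rays, as in the usual proof of property A for trees (Yu, 2000). Transporting tensors along horospheres is a familiar device in rigidity theory; compare Kanai (1993). The smoothing in Corollary 1.2 follows Bemelmans, Min-Oo and Ruh (1984).

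Lyons (2014) also asked about complex hyperbolic space. A series expansion settles this.

**Proposition 1.5.** *Complex hyperbolic spaces have strong negative type.*

## 2. Proofs

Unless stated otherwise, $X$ is simply connected and $\delta$-almost hyperbolic, of dimension $n=m+1\ge2$. We need only finitely many derivatives, and we take $\delta$ small enough to control them. Constants $C,c>0$ depend only on $n$, on the order of the derivative being bounded, and on their subscripts. We write $o(1)$ for a quantity that tends to $0$ with $\delta$, uniformly in $X$. Put $a:=\sqrt{1-\delta}$ and $A:=\sqrt{1+\delta}$.

Fix a Busemann function $b$. Let $V:=\nabla b$, let $\Phi_t$ be its flow, and let $\Sigma:=\{b=0\}$. By comparison,
$$a(g-db^2)\le\operatorname{Hess}b\le A(g-db^2).$$
The flow identifies $X$ with $\mathbb R\times\Sigma$ so that $V=\partial_t$ and $g=dt^2+g_t$, where
$$e^{2a\tau}g_t\le g_{t+\tau}\le e^{2A\tau}g_t\qquad(\tau\ge0).\tag{2.1}$$
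Our model of $\mathbb H^n$ is $\mathbb R\times\mathbb R^m$ with the metric $dt^2+e^{2t}|du|^2$. A subscript $\mathbb H$ refers to this model.

**Lemma 2.1.** *Fix $N$.*

(i) *The derivatives of orders $1,\dots,N$ of $b$, and those of $d$ on $\{d\ge1\}\subset X\times X$, are bounded by $C_N$.*

(ii) *Fix $L$. Given $x\in X$, put $t:=b-b(x)$, and let $u$ be normal coordinates at $x$ on the horosphere through $x$, extended to be constant along $V$. On the ball of radius $L$ in these coordinates, $g-g_{\mathbb H}$ and $d^2-d_{\mathbb H}^2$ are $o(1)$ in $C^N$.*

*Proof.* (i) Let $\ell:=d(x_0,y_0)\ge1$, and take Fermi coordinates $(\tau,v)$ along the geodesic through $x_0=(0,0)$ and $y_0=(\ell,0)$. The metric coefficients have bounded derivatives for $|v|<1$. For small $p=(p_1,p_2)\in\mathbb R^{2n}$, pull back the metric by
$$(\tau,v)\mapsto(\tau,v)+\beta(\tau)p_1+\beta(\tau-\ell)p_2,$$
where $\beta$ is smooth, supported in $[-1/3,1/3]$, and $\beta(0)=1$.

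A graph $v(\tau)$ represents the geodesic from $x_0+p_1$ to $y_0+p_2$ if it solves an equation
$$v''=F(\tau,v,v',p),\qquad v(0)=v(\ell)=0.$$
Here $F$ has bounded derivatives and $F(\tau,0,0,0)=0$. The linearization is the Jacobi operator $v''-\mathcal R(\tau)v$, with $\mathcal R\ge a^2$. By the maximum principle applied to $|v|^2$, its inverse $C^0\to C^2$ is bounded independently of $\ell$. The implicit function theorem therefore bounds the $p$-derivatives of $v$ independently of $\ell$.

The first variation formula expresses $\nabla d$ smoothly in terms of $p$, $v'(0)$ and $v'(\ell)$. This proves the claim for $d$. The claim for $b$ follows by sending one point to infinity.

(ii) Along any sequence with $\delta\to0$, the pointed manifolds converge smoothly to $\mathbb H^n$ in normal coordinates, and so do their squared distance functions. By (i), a subsequence of the functions $b-b(x)$ converges smoothly to a Busemann function of $\mathbb H^n$. Hence the coordinates $(t,u)$ converge, along a further subsequence, to horospherical coordinates. ∎

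We shall use interpolation in the following form. If $|f|\le\epsilon\le1$ on a unit ball, and the derivatives of $f$ up to order $N$ are bounded there, then $|\nabla^jf|\le C_N\epsilon^{1-j/N}$ at the center. By Lemma 2.1(i), we may take $N$ as large as we please.

For $x\ne y$, define
$$G(x,y):=-V_xV_y\,d(x,y),\qquad r:=\frac{d(x,y)+b(x)-b(y)}2,\qquad r':=d(x,y)-r.$$
Since ideal triangles are thin,
$$d(\Phi_{-r}x,\Phi_{-r'}y)\le C.\tag{2.2}$$

**Lemma 2.2.** *If $d(x,y)\ge1$, then*
$$0\le1-V_xd\le2e^{-2ar},\qquad|\nabla_yV_xd|\le Ce^{-a(2r+r')},\qquad|\nabla^jG|\le Ce^{-1.9\,d}.$$

*Proof.* Let $f$ be the restriction of $b$ to the unit-speed geodesic from $x$ to $y$. Then $f''\ge a(1-f')(1+f')$ and $\int(1-f')=2r$. Integrating gives $2\ge(1+f'(0))e^{2ar}$. This is the first bound, because $V_xd=-f'(0)$.

It follows that the component of $V$ normal to the geodesic has length at most $2e^{-ar}$ at $x$. Likewise it has length at most $2e^{-ar'}$ at $y$. Jacobi field comparison gives
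$$|\nabla_x\nabla_yd\,(v,w)|\le\frac{a\,|v^\perp|\,|w^\perp|}{\sinh(ad)}.$$
This yields the second bound and $|G|\le Ce^{-2ad}$. Interpolation gives the third. ∎

By a *test density* we mean a signed measure with smooth, compactly supported density. For such $\varphi$, define the test density $D\varphi$ by $(D\varphi)(f):=\varphi(Vf)$. It has total mass zero. Second derivatives of $d$ are $O(1/d)$ near the diagonal, hence locally integrable, so
$$Q(D\varphi)=\iint G\,d\varphi\,d\varphi.\tag{2.3}$$

Put $s:=(n+1)/2$. Choose a maximal $\frac12$-separated set $\{x_j\}\subset X$ and a partition of unity $\psi_j$ with bounded derivatives and $\operatorname{supp}\psi_j\subset B(x_j,1)$. Let $\|f\|_s^2:=\sum_j\|\psi_jf\|_{H^s(\mathbb R^n)}^2$, computed in normal coordinates, and let $\|\cdot\|_{-s}$ be the dual norm on densities. These are the usual Sobolev norms in bounded geometry (Triebel, 1992, Chapter 7). Up to uniform constants they do not depend on the choices made, and
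$$\|\varphi\|_{-s}^2\asymp\sum_j\|\psi_j\varphi\|^2_{H^{-s}(\mathbb R^n)}.$$

**Lemma 2.3.** *Let $k$ be a kernel on $\mathbb R^n\times\mathbb R^n$, supported in a ball of radius $L$ and smooth off the diagonal. Suppose that*
$$|(\partial_x+\partial_y)^\alpha\partial_y^\beta k|\le\eta\,|x-y|^{1-|\beta|}\qquad(|\alpha|,|\beta|\le2n+4).$$
*Then $\bigl|\iint k\,d\varphi\,d\varphi'\bigr|\le C_L\,\eta\,\|\varphi\|_{H^{-s}}\|\varphi'\|_{H^{-s}}$. The same holds if $k$ is smooth and these derivatives are bounded by $\eta$.*

*Proof.* Let $\hat k(\xi,\zeta)$ be the Fourier transform of $k(x,x+z)$ in $(x,z)$. Decompose the kernel smoothly into pieces on which $|z|\asymp2^{-i}$. The $i$th piece has transform at most
$$C_L\,\eta\,(1+|\xi|)^{-2n-4}\,2^{-i(n+1)}\min\{1,(2^{-i}|\zeta|)^{-n-2}\}.$$
Summing gives $|\hat k|\le C_L\eta(1+|\xi|)^{-2n-4}(1+|\zeta|)^{-2s}$. In the smooth case this bound is immediate.

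The integral in question is a constant times $\iint\hat k(\xi,\zeta)\hat\varphi(\zeta-\xi)\hat\varphi'(-\zeta)\,d\zeta\,d\xi$. Use $1+|\zeta-\xi|\le(1+|\xi|)(1+|\zeta|)$, apply the Cauchy–Schwarz inequality in $\zeta$, and integrate in $\xi$. ∎

We next need a quantitative form of strong negative type for the model space.

**Lemma 2.4.** *In $\mathbb H^n$, the following hold.*

(i) *If $\theta$ is a test density of mass zero supported in a ball of radius $L$, then $Q_{\mathbb H}(\theta)\ge c_L\|\theta\|_{-s}^2$.*

(ii) *For every test density $\varphi$, we have $Q_{\mathbb H}(D\varphi)\ge c\|\varphi\|_{-s}^2$.*

*Proof.* Use half-space coordinates $(u,y)$, where $y=e^{-t}$. Then $2yy'\cosh d_{\mathbb H}=|u-u'|^2+y^2+y'^2$. The mean of $\log(2\cosh\ell-2\cos\alpha)$ over $\alpha\in[0,2\pi]$ equals $\ell$ for $\ell\ge0$. Therefore
$$d_{\mathbb H}=\frac1{2\pi}\int_0^{2\pi}\log\bigl(|u-u'|^2+|y-y'e^{i\alpha}|^2\bigr)\,d\alpha-\log y-\log y'.$$

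Lift functions to $\mathbb R^m\times\mathbb C=\mathbb R^{n+1}$ by $\tilde f(u,w):=f(u,|w|)$. Lift $\theta$ to the measure $\tilde\theta$ that is invariant under rotation of $w$ and satisfies $\tilde\theta(\tilde f)=\theta(f)$. If $\theta$ has mass zero, then $Q_{\mathbb H}(\theta)$ is twice the logarithmic energy of $\tilde\theta$. This is a positive constant times $\int|\hat{\tilde\theta}|^2|\zeta|^{-n-1}\,d\zeta$. Hence
$$|\theta(f)|\le C\,Q_{\mathbb H}(\theta)^{1/2}\,\|\tilde f\|_{\dot H^s(\mathbb R^{n+1})}\tag{2.4}$$
whenever $\tilde f\in C_c^\infty(\mathbb R^{n+1})$. Multiplying test functions by a cutoff gives (i).

For (ii), let $f\in C_c^\infty(\mathbb H^n)$ and put $U(u,y):=\int_y^\infty f(u,y')\,dy'/y'$. Then $VU=f$. Also $\tilde U\in C_c^\infty(\mathbb R^{n+1})$, since $U$ is independent of $y$ for small $y$. We have
$$\tilde U(u,w)=\int_0^\infty\tilde f(u,e^\tau w)\,d\tau,\qquad\nabla_w\tilde U=-\tilde f\,w/|w|^2.$$
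Dilating $w$ by $e^\tau$ multiplies $L^2$ norms by $e^{-\tau}$ and commutes with Fourier multipliers in $u$. Since $|\zeta|^{2s}\le C\bigl(|\zeta_u|^{2s}+|\zeta_w|^2|\zeta|^{2s-2}\bigr)$, we obtain
$$\|\tilde U\|_{\dot H^s}\le C\|\tilde f\|_{\dot H^s}+C\bigl\|\tilde f\,w/|w|^2\bigr\|_{\dot H^{s-1}}.$$

Both norms on the right are unchanged when $f$ is translated in $u$ or dilated in $(u,y)$. Thus for the piece $\psi_jf$ they are at most $C\|\psi_jf\|_{H^s}$. These pieces have bounded overlap, so the squared norm of their sum is at most $C$ times the sum of their squared norms. This is clear for integer exponents. For an exponent $k+\frac12$, it follows from the expression $\iint|\nabla^kF(Z)-\nabla^kF(Z')|^2|Z-Z'|^{-n-2}$ for the squared norm of $F$.

Hence $\|\tilde U\|_{\dot H^s}\le C\|f\|_s$. Since $\varphi(f)=(D\varphi)(U)$, (ii) follows from (2.4). ∎

**Proof of Theorem 1.1.** The main step is to show that
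$$Q(D\varphi)\ge c\|\varphi\|_{-s}^2\tag{2.5}$$
for every test density $\varphi$.

Suppose first that $\varphi$ is supported in a ball of radius $3L$. In the coordinates of Lemma 2.1(ii), the operator $D$ is the same for $X$ as for $\mathbb H^n$. Near the diagonal, Taylor's formula writes $d^2$ as a positive quadratic form in $x-y$, whose coefficients are $C^N$-close to those for $d_{\mathbb H}^2$. Thus $d-d_{\mathbb H}$, times a cutoff, satisfies Lemma 2.3 with $\eta=o(1)$. If $\delta$ is small in terms of $L$, the two parts of Lemma 2.4 give
$$Q(D\varphi)\ge\tfrac12Q_{\mathbb H}(D\varphi)\ge c\|\varphi\|_{-s}^2.\tag{2.6}$$
The constant $c$ is independent of $L$, because the chart is $C^N$-close to an isometry.

Next we build a slowly varying partition of unity. Fix a nonzero smooth $\beta\ge0$ supported in $[1,2]$. For large $L$, define $F(x)\in\ell^2$ by
$$F_j(x):=\int_0^\infty\beta(t/L)\,\bigl(1-d(x_j,\Phi_{-t}x)\bigr)_+\,dt.$$
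At most $CL$ coordinates are nonzero, and $\|F(x)\|\asymp\sqrt L$. If $d(x,x')\le2$ and $\tau:=b(x')-b(x)$, then $d(\Phi_{-t}x,\Phi_{-t-\tau}x')\le Ce^{-at}$. Hence $|F_j(x)-F_j(x')|\le C/L$ for all $j$.

Let $\chi=(\chi_j)$ be $\sum_i\psi_iF(x_i)$ divided by its norm. Then
$$\sum_j\chi_j^2=1,\qquad\operatorname{supp}\chi_j\subset B(x_j,3L),\qquad\|\nabla^k\chi\|_{\ell^2}\le C/L\quad(k\ge1).$$
Put $w(x,y):=\frac12\|\chi(x)-\chi(y)\|^2=1-\sum_j\chi_j(x)\chi_j(y)$. By (2.3),
$$Q(D\varphi)=\sum_jQ\bigl(D(\chi_j\varphi)\bigr)+\iint Gw\,d\varphi\,d\varphi.\tag{2.7}$$
The Leibniz rule and interpolation between integer exponents give $\sum_j\|\chi_jf\|_s^2\le C\|f\|_s^2$. Since $\varphi(f)=\sum_j(\chi_j\varphi)(\chi_jf)$, it follows that $\sum_j\|\chi_j\varphi\|_{-s}^2\ge c\|\varphi\|_{-s}^2$. By (2.6), the sum in (2.7) is at least $c\|\varphi\|_{-s}^2$.

We now bound the last term of (2.7). In coordinates, at bounded distance from the diagonal,
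$$|(\partial_x+\partial_y)^\alpha\partial_y^\beta G|\le C|x-y|^{-1-|\beta|},\qquad|(\partial_x+\partial_y)^\alpha\partial_y^\beta w|\le CL^{-2}|x-y|^{2-|\beta|}.$$
Farther away, $w$ and its derivatives are at most $CL^{-2}(1+d)^2$. Lemmas 2.2 and 2.3 therefore give
$$\Bigl|\iint Gw\,d\varphi\,d\varphi\Bigr|\le CL^{-2}\sum_{i,j}e^{-1.8\,d(x_i,x_j)}\|\psi_i\varphi\|_{H^{-s}}\|\psi_j\varphi\|_{H^{-s}}.$$

Apply Schur's test with weights $e^{-1.7\,b(x_j)}$. Fix $x=x_i$. By (2.2) and volume comparison, at most $Ce^{mAq}$ points $y=x_j$ have $\lfloor r\rfloor=p$ and $\lfloor r'\rfloor=q$. Since $d=r+r'$ and $b(y)-b(x)=r'-r$,
$$\sum_je^{-1.8\,d(x_i,x_j)}\,e^{-1.7\,(b(x_j)-b(x_i))}\le C\sum_{p,q\ge0}e^{-0.1\,p}\,e^{(mA-3.5)q}.$$
This is finite because $m\le3$, which is our only use of the dimension. Thus the last term of (2.7) is at most $CL^{-2}\|\varphi\|_{-s}^2$ in absolute value. Choosing first $L$ and then $\delta$ proves (2.5).

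Now let $\theta$ be a test density of mass zero. Put
$$\varphi_T:=\gamma(b+T)\int_0^\infty(\Phi_{-t})_*\theta\,dt,$$
where $\gamma$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $T$, we have $D\varphi_T=\theta-\theta_T$. Here $\theta_T$ is an average of the projections of $\theta$ along $V$ to the horospheres $\{b=\tau\}$ with $-T\le\tau\le1-T$.

Each projection has mass zero, bounded total variation, and support of diameter $O(e^{-aT})$. Since $d$ is Lipschitz in each variable, $Q(D\varphi_T)\to Q(\theta)$. Moreover, for $f\in C_c^\infty(X)$ and large $T$, we have $\theta(f)=\varphi_T(Vf)$. By (2.5),
$$c\,|\theta(f)|^2\le\|Vf\|_s^2\,Q(\theta).$$
Smooth compactly supported probability densities are dense in $P_1(X)$ for the Wasserstein distance $W_1$, and both sides are continuous for that distance. Hence the inequality holds for $\theta=\mu-\nu$ with $\mu,\nu\in P_1(X)$. It shows that $Q(\mu-\nu)>0$ unless $\mu=\nu$. ∎

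**Proof of Corollary 1.2.** By Shi (1989), a complete Ricci flow starting from the given metric exists on a fixed interval $[0,t_0]$, with $|\nabla^j\mathrm{Rm}|\le C_jt^{-j/2}$. Let $E$ be $\mathrm{Rm}$ minus the tensor of constant curvature $-1/(1+6t)$.

In Uhlenbeck's moving frame, $(\partial_t-\Delta)\mathrm{Rm}$ is quadratic in $\mathrm{Rm}$, and the subtracted tensor solves the same equation. Thus $(\partial_t-\Delta)|E|^2\le C|E|^2$. The maximum principle for bounded subsolutions gives $|E(t_0)|\le C\delta$. Interpolating with Shi's bounds, we get $|\nabla^jE(t_0)|=o(1)$ for each $j$.

After rescaling, the metric at time $t_0$ therefore lifts to one satisfying Theorem 1.1. The fundamental group acts properly on the universal cover, so $\gamma\mapsto d(o,\gamma o)$ is a proper, conditionally negative definite function. This is the Haagerup property. ∎

We turn to higher dimensions. Let $h_t(u)\in\operatorname{Sym}^2T_u\Sigma$ be the inverse of $g_t(u)$, and write $|\cdot|_t$ for tensor norms with respect to $g_t$. Let $\Omega\subset\Sigma$ be a unit ball, identified with the unit ball of $\mathbb R^m$ by normal coordinates.

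For distinct $u,u'\in\Omega$, define $\sigma=\sigma(u,u')$ by $d\bigl((\sigma,u),(\sigma,u')\bigr)=1$. Then $\sigma\ge-C$. If $x=(t,u)$ and $y=(t',u')$ with $t,t'\ge\sigma$, then $d(x,y)\ge1$, and thinness of triangles gives
$$|r-(t-\sigma)|\le C,\qquad|r'-(t'-\sigma)|\le C.\tag{2.8}$$

**Lemma 2.5.** *For distinct $u,u'\in\Omega$, there is a bilinear form $K=K_{u,u'}$ on $\operatorname{Sym}^2T_u\Sigma\times\operatorname{Sym}^2T_{u'}\Sigma$ with the following properties.*

(i) $|K(S,S')|\le C|S|_\sigma|S'|_\sigma$.

(ii) *If $R\ge\sigma$ and $t,t'\in[R,R+T]$, then*
$$\bigl|G\bigl((t,u),(t',u')\bigr)-K(h_t,h_{t'})\bigr|\le C_T\,e^{-(4a+1/2)(R-\sigma)}.$$

(iii) *Put $z:=u-u'$ and $\omega:=z/|z|$. Uniformly for $S,S'$ bounded and $|z|$ bounded below,*
$$K(S,S')=\frac8{|z|^4}\bigl(2\langle S\omega,\omega\rangle\langle S'\omega,\omega\rangle-\langle S\omega,S'\omega\rangle\bigr)+o(1).$$

*Proof.* Let $P$ and $P'$ be the differentials of $d$ in $u$ and in $u'$, and let $\Pi$ be its mixed differential in $(u,u')$. The eikonal equations are
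$$(\partial_td)^2+h_t(P,P)=1,\qquad(\partial_{t'}d)^2+h_{t'}(P',P')=1.$$
Differentiate the first in $t'$ and the second in $u$, and eliminate $\partial_{t'}P$. The result is
$$(\partial_td)(\partial_{t'}d)\,G=-\Pi(h_tP,\,h_{t'}P').\tag{2.9}$$

Put $\rho:=R-\sigma$ and $e:=1-\partial_td$. Lemma 2.2, (2.8) and interpolation give
$$|\nabla_xe|\le C_Te^{-1.9\rho},\qquad|\nabla_ye|+|\nabla_x\nabla_ye|\le C_Te^{-2.9\rho}.$$
These bound $\partial_tP$, $\partial_tP'$ and $\partial_t\Pi$. By (2.1), passing to the norm $|\cdot|_\sigma$ costs at most a factor $C_Te^{A\rho}$ for each index. Thus all three derivatives have $|\cdot|_\sigma$-norm at most $C_Te^{-\rho/2}$. The same is true of the derivatives in $t'$.

At $t=t'=\sigma$, the tensors $P,P',\Pi$ are bounded by $C$. Integrating along $t=t'$, we find that they have limits $P_\infty,P'_\infty,\Pi_\infty$ bounded by $C$. On $[R,R+T]^2$ they differ from these limits by at most $C_Te^{-\rho/2}$. Define
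$$K(S,S'):=-\Pi_\infty(SP_\infty,\,S'P'_\infty).$$
Then (i) is clear. Part (ii) follows from (2.9) and Lemma 2.2, since $|h_t|_\sigma,|h_{t'}|_\sigma\le Ce^{-2a\rho}$.

The convergence along $t=t'$ is uniform in $X$. By Lemma 2.1(ii), it therefore suffices to verify (iii) in $\mathbb H^n$. There $d-t-t'\to2\log|z|$ with all derivatives, so
$$P_\infty=-P'_\infty=\frac{2\omega}{|z|},\qquad\Pi_\infty=-\frac{2(I-2\,\omega\otimes\omega)}{|z|^2}.$$
This gives (iii). ∎

For $\omega$ uniformly distributed on $S^{m-1}$, we have
$$\mathbf E\bigl[2\langle S\omega,\omega\rangle^2-|S\omega|^2\bigr]=\frac{2(\operatorname{tr}S)^2-(m-2)|S|^2}{m(m+2)}.\tag{2.10}$$
This is negative when $m>2$ and $S\ne0$ is traceless. The next lemma identifies tensor fields on which negative type nevertheless forces positivity.

**Lemma 2.6.** *Suppose that $X$ has negative type. Let $S$ be a continuous section of $\operatorname{Sym}^2T\Sigma$ over $\Omega$. Assume that there are constants $B$, $0<\lambda\le A$ and $\kappa>4\lambda$ such that*
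$$|S|_t\le Be^{2\lambda t},\qquad du\le Be^{-\kappa t}\,d\mathrm{vol}_{g_t}\qquad(t\ge0).$$
*Assume also that for every $\eta>0$ there are $T$, $B'$ and arbitrarily large $R$ such that*
$$S(u)=\int_R^{R+T}c(t,u)\,h_t(u)\,dt,\qquad|c|\le B'e^{2\lambda R},\tag{2.11}$$
*for all $u$ in a set $\Omega_R\subset\Omega$ with $|\Omega\setminus\Omega_R|<\eta$, where $c$ is measurable. Then the integral*
$$I(S):=\iint_{\Omega^2}K\bigl(S(u),S(u')\bigr)\,du\,du'$$
*converges absolutely and is nonnegative.*

*Proof.* For fixed $u$, the set $\{u':\sigma\ge t\}$ has $g_t$-volume at most $C$. Its Lebesgue measure is therefore at most $CBe^{-\kappa t}$. Hence $e^{4\lambda\sigma}$ is integrable on $\Omega^2$, and Lemma 2.5(i) gives absolute convergence.

Let $\varphi_R:=c(t,u)\,dt\,du$ on $[R,R+T]\times\Omega_R$. By (2.3) and smooth approximation, $\iint G\,d\varphi_R\,d\varphi_R\ge0$. Fix $\eta$ and let $R\to\infty$.

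Pairs with $\sigma>R$ correspond to points at distance at most $1+2T$. Since $G$ is uniformly locally integrable, their contribution is $O(e^{(4\lambda-\kappa)R})$.

For a pair with $\sigma\le R$, integrate over $t$ and $t'$. By Lemma 2.5(ii) and (2.11), the result is $K(S(u),S(u'))$ plus an error
$$O\bigl(e^{4\lambda R}e^{-(4a+1/2)(R-\sigma)}\bigr)=O\bigl(e^{4\lambda\sigma}e^{-(R-\sigma)/4}\bigr).$$
The integral of this error tends to zero by dominated convergence. Thus $\liminf_R\iint_{\Omega_R^2}K(S,S)\ge0$. Now let $\eta\to0$. ∎

**Proof of Theorem 1.3.** Hyperbolic space has negative type. Conversely, let $X$ be the universal cover of a closed manifold $M$ whose curvature is not constant. We shall find a field $S$ that satisfies the hypotheses of Lemma 2.6 on $S$ and has $I(S)<0$.

Every unit vector $v$ is the gradient at its foot point of a Busemann function, unique up to a constant. It therefore determines tensors $h_t(v)\in\operatorname{Sym}^2(v^\perp)$. Explicitly, $h_t=(J_t^*J_t)^{-1}$, where $J_t$ is the unstable Jacobi tensor with $J_0=I$. These tensors depend continuously on $(t,v)$. Put
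$$\mathcal S(v):=\operatorname{span}\{h_t(v):t\in\mathbb R\},$$
and let $k$ be the largest dimension of these spaces.

If $k=1$, then every horosphere is umbilical. The Riccati equation then shows that each Jacobi operator is scalar on $v^\perp$, so the curvature is constant by Schur's theorem. Hence $k\ge2$.

We use two standard facts (Anosov and Sinai, 1967). The geodesic flow of $M$ is ergodic for Liouville measure. Moreover, on each horosphere, the forward orbit of Lebesgue-almost every outward normal is equidistributed.

Let $U_T$ be the set of unit vectors $v$ of $M$ for which $\{h_t(v):0\le t\le T\}$ spans a space of dimension $k$. These sets are open, increasing in $T$, and eventually nonempty. Their union contains every vector whose forward orbit meets one of them, so it has full measure. Thus we can choose $T$ and an open set $\mathcal O$, with closure in $U_T$, whose measure is as near to $1$ as we wish. For $v\in\mathcal O$, every $S\in\mathcal S(v)$ has a representation
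$$S=\int_0^Tc(t)\,h_t(v)\,dt,\qquad\sup|c|\le B_{\mathcal O}|S|.\tag{2.12}$$
Indeed, take the solution $c$ of least $L^2$ norm. It depends continuously on $(v,S)$, because the rank is constant on the compact set $\overline{\mathcal O}$.

Fix one such $\mathcal O$. Choose $v_0$ whose orbit visits $\mathcal O$ at arbitrarily large negative times. Take $b$ and $\Omega$ so that $V(0,0)=v_0$. Since $k\ge2$, there is a traceless $S_0\in\mathcal S(v_0)$ with $|S_0|_0=1$. If $V(-R_0,0)\in\mathcal O$, then (2.1) and (2.12) give
$$S_0=\int_{-R_0}^{-R_0+T}c(t)\,h_t(0)\,dt,\qquad|c|\le B_{\mathcal O}\,e^{-2aR_0}.$$
With the same function $c$, define
$$S(u):=\int_{-R_0}^{-R_0+T}c(t)\,h_t(u)\,dt\ \in\ \mathcal S\bigl(V(0,u)\bigr).$$

We claim that $S=S_0+o(1)$ on $\Omega$ when $R_0$ is large enough. Let $\nabla^t$ be the Levi-Civita connection of $g_t$. Lemma 2.1(ii) gives
$$|\partial_t\nabla^t|_t\le C|\nabla^t\partial_tg_t|_t=o(1).$$
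The tensor $\partial_t\nabla^t$ has one upper and two lower indices. For $t\le0$, (2.1) therefore yields $|\partial_t\nabla^t|_0\le o(1)\,e^{(A-2a)|t|}$. Hence $\nabla^{-\infty}:=\lim_{t\to-\infty}\nabla^t$ exists, and
$$|\nabla^{-\infty}-\nabla^t|_0\le o(1)\,e^{-|t|/2}\qquad(t\le0).$$
Since $\nabla^th_t=0$ and $|h_t|_0\le Ce^{2A|t|}$, we get
$$|\nabla^{-\infty}S|_0\le C_TB_{\mathcal O}\,e^{(2A-2a-1/2)R_0},$$
which tends to $0$ as $R_0\to\infty$. On $\Omega$, the connection $\nabla^{-\infty}$ differs from the coordinate connection by $o(1)$. This proves the claim. Fix such an $R_0$.

By (2.1), the first hypotheses of Lemma 2.6 hold with $\lambda=A$, $\kappa=ma$ and $B$ depending only on $n$. Since $m\ge5$, we have $\kappa-4\lambda\ge\frac12$. Given $\eta$, choose a new set $\mathcal O$ of measure close to $1$, and put $\Omega_R:=\{u\in\Omega:V(R,u)\in\mathcal O\}$. By equidistribution, $|\Omega\setminus\Omega_R|<\eta$ for arbitrarily large $R$. Applying (2.12) at $V(R,u)$ gives (2.11).

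It remains to compute $I(S)$. The tail bound for $\sigma$ in the proof of Lemma 2.6 shows that the functions $K(S,S)$ are uniformly integrable, independently of $M$. By Lemma 2.5(iii), the rotational symmetry of $\Omega$, and (2.10),
$$I(S)=-\frac{8(m-2)}{m(m+2)}\iint_{\Omega^2}\frac{du\,du'}{|u-u'|^4}+o(1).$$
This is negative for small $\delta$. By Lemma 2.6, $X$ does not have negative type. ∎

**Proof of Proposition 1.4.** Put
$$\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_4):=\operatorname{diag}(1,\,1+\epsilon,\,1+3\epsilon,\,1+3\epsilon).$$
Give $\mathbb R\times\mathbb R^4$ the metric $dt^2+\sum_ie^{2\lambda_it}du_i^2$. This space is homogeneous and converges smoothly to $\mathbb H^5$ as $\epsilon\to0$. It is thus $\delta$-almost hyperbolic, with $\delta\to0$ as $\epsilon\to0$.

Take $b=t$ and the constant field $S:=\operatorname{diag}(1,-1,0,0)$. Here $h_t=e^{-2t\Lambda}$. Three distinct exponentials are linearly independent on $[0,1]$, so (2.11) holds on all of $\Omega$ with $T=1$ and $\lambda=\lambda_2$. The other hypotheses on $S$ in Lemma 2.6 hold with $\kappa=\operatorname{tr}\Lambda=4+7\epsilon$. It therefore suffices to show that $I(S)<0$.

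By translation invariance, $K(S,S)$ is a function $k_S(z)$ of $z=u-u'$, and
$$I(S)=\int k_S(z)\,|\Omega\cap(\Omega+z)|\,dz.$$
The isometries $(t,u)\mapsto(t+\tau,e^{-\tau\Lambda}u)$ show that $k_S(e^{-\tau\Lambda}z)=k_{S_\tau}(z)$, where
$$S_\tau:=\operatorname{diag}(e^{2\lambda_1\tau},-e^{2\lambda_2\tau},0,0).$$

The region $|z|\ge1$ contributes $O(1)$ to $I(S)$. For $|z|<1$, write $z=e^{-\tau\Lambda}\omega$ with $\tau>0$ and $|\omega|=1$. Then $dz=e^{-\kappa\tau}\langle\Lambda\omega,\omega\rangle\,d\tau\,d\omega$ and $|\Omega\cap(\Omega+z)|=|\Omega|+O(e^{-\tau})$. For $m=4$, the right side of (2.10) at $S_\tau$ equals $-\frac16e^{2(\lambda_1+\lambda_2)\tau}$. Also $|S_\tau|^2\le2e^{4\lambda_2\tau}$. Lemma 2.5(iii) now gives, with an absolute constant $c_0>0$,
$$I(S)=-c_0\int_0^\infty e^{-5\epsilon\tau}\,d\tau+o(1)\int_0^\infty e^{-3\epsilon\tau}\,d\tau+O(1)=\frac{-c_0/5+o(1)}{\epsilon}.$$
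This is negative for small $\epsilon$. ∎

**Proof of Proposition 1.5.** In the unit ball of $\mathbb C^n$, the distance is given, up to scale, by
$$\cosh^2d(z,w)=\frac{|1-\langle z,w\rangle|^2}{(1-|z|^2)(1-|w|^2)}.$$
The expansion of $\operatorname{arcosh}$ at infinity gives
$$-d=-\log(2\cosh d)+\sum_{k\ge1}c_k\cosh^{-2k}d,\qquad c_k:=\frac1{2k\,4^k}\binom{2k}k,$$
and $\sum_kc_k<\infty$.

Let $\theta=\mu-\nu$ with $\mu,\nu\in P_1$. Up to integrable functions of one variable, which do not affect $Q(\theta)$, the first term equals
$$-\log|1-\langle z,w\rangle|=\operatorname{Re}\sum_{j\ge1}\langle z,w\rangle^j/j.$$
This kernel is positive semidefinite, and its diagonal is integrable because the first moments are finite. Each kernel $\cosh^{-2k}d$ is positive semidefinite by the binomial series. Keeping only the term $k=1$, we obtain
$$Q(\theta)\ge c_1\sum_{\alpha,\beta}\frac{|\alpha|!}{\alpha!}\,\frac{|\beta|!}{\beta!}\,\Bigl|\int z^\alpha\bar z^\beta\,(1-|z|^2)\,d\theta(z)\Bigr|^2,$$
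where $\alpha$ and $\beta$ range over multi-indices. If $Q(\theta)=0$, then every moment of $(1-|z|^2)\,\theta$ vanishes. By the Stone–Weierstrass theorem, $\theta=0$. ∎
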